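\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\kk}{\mathbf k}
\newcommand{\ep}{\varepsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Rm}{\mathrm{Rm}}

\begin{document}
\title{The blow-up rate of K\"ahler-Ricci flow on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any Fano manifold and $\omega(t)$ any solution of the normalized K\"ahler-Ricci flow in $2\pi c_1(M)$. We prove that $\max_M|\Rm(\omega(t))|=e^{\gamma t+o(t)}$, where $\gamma$ is an algebraic invariant of $M$, obtained by a finite iteration of normalized volume minimization. In particular, every type II singularity on a Fano manifold has a blow-up exponent, and this exponent does not depend on the initial metric. It is positive exactly when the semistable degeneration of $M$ is singular. The same construction determines the exponential rates of distances along the flow, and the Ricci-flat cones which appear at intermediate scales.
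\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Fano manifold of dimension $n$. The normalized K\"ahler-Ricci flow
\begin{equation}\label{KRF}
\frac{\partial\omega(t)}{\partial t}=-{\rm Ric}(\omega(t))+\omega(t),\qquad\omega(0)=\omega_0\in2\pi c_1(M),
\end{equation}
exists for all $t\ge0$ \cite{Cao}. A solution is of type I if its curvature stays bounded, and of type II otherwise. The scalar curvature is always bounded, by an estimate of Perelman \cite{ST} which Jian and Song \cite{JS} have extended to all finite time singularities of K\"ahler-Ricci flow.

The limit of (\ref{KRF}) is now well understood. By the solution of the Hamilton-Tian conjecture \cite{TZ,CW,Bam}, it is a K\"ahler-Ricci soliton on a $\mathbb Q$-Fano variety $M_\infty$. Chen, Sun and Wang \cite{CSW} showed that $M_\infty$ is reached by two degenerations
$$M\rightsquigarrow W\rightsquigarrow M_\infty .$$
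Han and Li \cite{HL} proved that both are determined by $M$ alone. We call $W$ the \emph{semistable degeneration} of $M$.

Li, Tian and Zhu \cite{LTZ} discovered that type II solutions exist. Their examples are group compactifications. The degenerations of such manifolds were later computed in \cite{LL}, and those of a family of threefolds in \cite{MW}. These results describe where the flow ends, but not how its singularities form. One would like to know how fast the curvature grows, whether it has a definite rate at all, and whether the rate depends on $\omega_0$. We answer these questions, at exponential order, for all Fano manifolds.

\begin{theo}\label{main}
Let $M$ be a Fano manifold, and let $\gamma(M)\in[0,\infty)$ be the algebraic invariant of Definition \ref{gamma}. Then every solution of (\ref{KRF}) satisfies
$$\lim_{t\to\infty}\frac1t\log\max_M|\Rm(\omega(t))|=\gamma(M).$$
Moreover, $\gamma(M)>0$ if and only if $W$ is singular. Only countably many numbers occur as $\gamma(M)$.
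\end{theo}

For the unnormalized flow, which becomes extinct at a time $T$, this reads
$$\max_M|\Rm|(\cdot,\tau)=(T-\tau)^{-1-\gamma(M)+o(1)}.$$

The idea behind $\gamma(M)$ is the following. The degeneration $M\rightsquigarrow W$ defines a model of $M$ over a field of generalized power series in $\ep=e^{-t/2}$. A point $x$ over this field should be thought of as a point of $M$ which moves with $t$. It specializes to a point of $W$. We zoom in at $x$, using the weights of the valuation which minimizes Li's normalized volume \cite{Li} at that point. For a while we see a fixed cone. At a certain depth the terms of the equations which involve $\ep$ reappear, the cone is partially smoothed, and we continue with the minimizer of the new singularity. After finitely many steps we arrive at a smooth point. The number $\gamma(M)$ is the largest total depth, as $x$ varies.

The intermediate steps also have a geometric meaning. Let $d_t$ be the distance of $\omega(t)$, and let
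$$r_{\Rm}(x,t)=\sup\{r\le1:\ |\Rm(\omega(t))|\le r^{-2}\text{ on }B_t(x,r)\}.$$

\begin{theo}\label{second}
Let $\omega(t)$ be a solution of (\ref{KRF}) on a Fano manifold $M$.
\begin{itemize}
\item[(1)] For $x\neq y$ in $M$, the limits of $t^{-1}\log r_{\Rm}(x,t)$ and $t^{-1}\log d_t(x,y)$ exist. They are algebraic invariants of $(M,x)$ and $(M,x,y)$.
\item[(2)] If $r'_{\Rm}$ belongs to another solution, then $r'_{\Rm}(x,t)=e^{o(t)}r_{\Rm}(x,t)$ uniformly in $x\in M$.
\item[(3)] Let $x\in M$. For all but finitely many $\lambda>0$, every pointed limit of $(M,e^{\lambda t}\omega(t),x)$ as $t\to\infty$ is a Ricci-flat K\"ahler cone. As a graded affine variety, it is the K-polystable degeneration of a K-semistable Fano cone which is constructed algebraically from $(M,x,\lambda)$.
\end{itemize}
\end{theo}

The closest earlier work concerns K\"ahler-Einstein metrics. Donaldson and Sun \cite{DS2} described the tangent cones of their limits by a two-step degeneration, which was characterized algebraically in \cite{LX,LWX}. Sun \cite{Sun} proved that a non-collapsed polarized sequence has a finite chain of bubbles at each point. He and de Borbon-Spotti \cite{dBS} asked for an algebraic description of the bubbles. Odaka \cite{Od} constructed algebraic candidates for one-parameter families by weighted rescaling, and the zooming procedure above is modeled on this picture. We also borrow the three circles argument and the use of multigraded Hilbert schemes from \cite{DS2}. For the flow itself, Lam \cite{Lam} has found finer asymptotics when $M$ is K-semistable and $M_\infty$ is smooth, a case in which the curvature stays bounded.

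The main difficulty in Theorem \ref{main} is that nothing is known about the motion of the point where the curvature is largest. We therefore work with arbitrary sequences $(x_i,t_i)$. An ultrafilter turns such a sequence into a point of $M$ over Robinson's non-Archimedean field \cite{LR}; see \cite{DHL} for a related use of such fields. We show that the metric balls of radius $e^{-\lambda t_i/2}$ become subsets cut out by polynomial inequalities, that their reductions are klt varieties, and that they shrink in the direction of the volume minimizer. These properties determine the balls uniquely. Since the field does not depend on the sequence, up to isomorphism, the limit in Theorem \ref{main} exists.

Section 2 collects the known results which we use. In Section 3 we define $\gamma(M)$ and state Theorem \ref{balls}, from which the two theorems above follow. It is proved in Sections 4 and 5. Theorems \ref{main} and \ref{second} are deduced in Section 6, and Section 7 computes the invariant in two local models.

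\section{Preliminaries}

\subsection{Normalized volumes}
Let $p$ be a klt point of an $n$-dimensional variety $Z$ over an algebraically closed field of characteristic zero. The normalized volume of a valuation $w$ centered at $p$ is $A_Z(w)^n\vol(w)$, where $A_Z$ is the log discrepancy \cite{Li}. Its infimum is denoted by $\hvol(p,Z)$. A \emph{Fano cone} is a klt affine variety with a positive real grading. It is K-semistable if and only if the valuation defined by the grading is a minimizer at the vertex \cite{LX}. We need four facts.
\begin{itemize}
\item[(V1)] A minimizer exists and is unique up to scaling \cite{Bl,XZ1}. We always normalize it by $A_Z(w)=n$.
\item[(V2)] $\hvol(p,Z)\le n^n$, with equality if and only if $p$ is smooth \cite{LiuX}. Only finitely many values of $\hvol$ lie above a given positive number \cite{XZ2}.
\item[(V3)] $\hvol$ is lower semicontinuous in $\mathbb Q$-Gorenstein flat families of klt points over a normal complex variety \cite{BL}.
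\item[(V4)] Let $w$ be quasi-monomial and centered at $p$. If $\gr_w\mathcal O_{Z,p}$ is finitely generated and defines a K-semistable Fano cone, then $w$ is a minimizer. It has the same log discrepancy and volume as the valuation defined by the grading \cite{LX}.
\end{itemize}

\subsection{Estimates along the flow}
Put $L=K_M^{-m}$ with $m$ sufficiently divisible, and let $h_t$ be a metric on $L$ with curvature $m\omega(t)$. Write $\omega-{\rm Ric}(\omega)=\sqrt{-1}\partial\bar\partial u$. By Perelman's estimates, $u$ can be normalized so that $|u|+|\nabla u|+|\Delta u|\le C$. The Sobolev constant is bounded, and balls of radius $r\le1$ have volume comparable to $r^{2n}$ (see \cite{CW}). The following hold with constants independent of $t$.
\begin{itemize}
\item[(E1)] If $f$ is holomorphic on $B(y,r)$ and $r\le1$, then
$$\sup_{B(y,r/2)}\big(|f|^2+r^2|\nabla f|^2\big)\le Cr^{-2n}\int_{B(y,r)}|f|^2 .$$
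The same holds for sections of $L^k$ with $r=k^{-1/2}$. This is Moser iteration, with the term $\partial\bar\partial u$ in the Bochner formula integrated by parts \cite[Section 5]{TZ}.
\item[(E2)] The metric $e^{-u}\omega^n$ on $K_M^{-1}$ has curvature $\omega$. So H\"ormander's estimate \cite{Dem} applies to $L^k$ with any singular metric of nonnegative curvature. For the metric $h_t^k$ it solves $\bar\partial g=\alpha$ with $\int|g|^2\le Ck^{-1}\int|\alpha|^2$.
\item[(E3)] For every $k\ge1$ and $y\in M$ there is $\sigma\in H^0(M,L^k)$ with $|\sigma(y)|=1$ and $\int|\sigma|^2\le Ck^{-n}$. This is the partial $C^0$-estimate \cite[Theorem 1.3]{CW}, applied to the flow rescaled by $k$.
\item[(E4)] For $t\ge1$ we have $e^{-Ct}\omega_0\le\omega(t)\le e^{Ct}\omega_0$ and $|\Rm|\le e^{Ct}$. Indeed, the K\"ahler potential is $O(t)$. So the first bound is Yau's second order estimate, and the second follows from the interior estimates of \cite{SW}.
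\end{itemize}

Given $(x,t)$, let $s_0\in H^0(M,L)$ be the section given by (E3) at $x$. There is a uniform $r_0>0$ such that $|s_0|\ge1/2$ on $B(x,2r_0)$. Let $\theta$ be a constant multiple of $s_0$ whose length at $x$, measured by $\omega(t)$, is $1$. Then $\log|\theta|_{\omega(t)}$ has bounded gradient on $B(x,2r_0)$.

\begin{theo}[{\cite[Theorems 1.2, 1.5 and Section 2]{CW}}]\label{CW}
Let $t_i\to\infty$, $x_i\in M$ and $0<r_i\le1$. A subsequence of $(M,r_i^{-2}\omega(t_i),x_i)$ converges in the pointed Gromov-Hausdorff topology to an irreducible normal complex space $(Y,o)$, and volumes converge. The convergence is smooth on the set of points of volume density $1$. Its complement is closed, of Minkowski codimension at least $4$. If $r_i\to0$, then $Y$ is Ricci-flat and the volume ratio of $B(o,R)$ is nonincreasing in $R$. If this ratio is constant, $Y$ is a metric cone with vertex $o$.
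\end{theo}

Suppose that $Y$ is such a cone. Its dilations are holomorphic. As in \cite[Section 2.3]{DS2}, it follows from normality that $Y$ is an affine variety with coordinate ring $R(Y)=\bigoplus_{a\ge0}R_a(Y)$, where $R_a(Y)$ consists of the holomorphic functions which are homogeneous of degree $a$. Every holomorphic function on $B(o,R)$ has an $L^2$-orthogonal expansion in homogeneous ones.

The rescaled sections $\theta$ converge to a section of $K_Y^{-m}$ of constant length $1$. Hence $Y$ is klt, its metric is a weak Ricci-flat K\"ahler cone metric, and its grading has log discrepancy $n$. Such a cone is K-polystable, and its volume density is $\hvol(o,Y)/n^n$ \cite{CS,LX,LWX}. By volume minimization, the degrees $a$ with $R_a(Y)\ne0$ are algebraic numbers \cite{MSY,DS2}. By (V2), the densities of all these cones form a finite set.

\subsection{The semistable degeneration}
For a valuation $v$ on $M$, let ${\rm DH}_v$ be the limit distribution of $v/k$ on $H^0(M,K_M^{-k})$. The functional $A_M(v)+\log\int e^{-s}\,{\rm DH}_v(ds)$ has a unique minimizer $v_M$, which may be the trivial valuation \cite{HL,BLXZ}. A basis $\{e_\alpha\}$ of $H^0(M,L^k)$ is \emph{adapted} if $v_M(\sum c_\alpha e_\alpha)=\min\{v_M(e_\alpha):c_\alpha\neq0\}$.

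The growth rates of $L^2$-norms along the flow define a filtration, whose weights and multiplicities are those of the soliton vector field on $M_\infty$ \cite[Section 3]{CSW}. By \cite{DeS,HL} it is the filtration of $v_M$, up to a shift. We use these results in the following form.

\begin{theo}\label{CSW}
The graded ring of $\bigoplus_kH^0(M,L^k)$ with respect to $v_M$ is generated by its part with $k=1$, and it defines the $\mathbb Q$-Fano variety $W$. After multiplying $h_t$ by a function of $t$, an adapted basis of $H^0(M,L)$ satisfies $\|e_\alpha\|^2_{L^2}=e^{-v_M(e_\alpha)t+o(t)}$, and its Gram determinant is $e^{-\sum v_M(e_\alpha)t+o(t)}$.
\end{theo}

We fix this normalization of $h_t$. The Gram matrix of the sections $e^{v_M(e_\alpha)t/2}e_\alpha$ has trace $e^{o(t)}$ and determinant $e^{o(t)}$, so all its eigenvalues are $e^{o(t)}$. By (E1) and (E3),
\begin{equation}\label{model}
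\sum_\alpha e^{v_M(e_\alpha)t}|e_\alpha|^2_{h_t}=e^{o(t)}\quad\text{uniformly on }M.
\end{equation}

\section{The invariant $\gamma(M)$}

\subsection{Canonical paths}
Fix an algebraically closed extension $\kk$ of $\C$ whose transcendence degree is the cardinality of the continuum. Let $\K=\kk((\ep^{\R}))$ be the field of series $\sum c_a\ep^a$ with $c_a\in\kk$ and well-ordered support in $\R$. It is algebraically closed. Its valuation $\val$ is the smallest exponent, and its valuation ring is denoted by $\K^\circ$.

Put $X=M\times\Spec\K$. Using adapted bases, define on $H^0(X,L^k)$
$$\nu\Big(\sum c_\alpha e_\alpha\Big)=\min_\alpha\big(\val c_\alpha+v_M(e_\alpha)\big).$$
The sections with $\nu\ge0$ form a graded $\K^\circ$-algebra. Its Proj is a flat projective scheme $\mathcal X$ over $\K^\circ$, with generic fibre $X$ and special fibre $W_\kk$. The reduction map $X(\K)\to W(\kk)$, $x\mapsto\bar x$, is surjective.

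Fix $x\in X(\K)$. Let
$$D_0=\{y\in X(\K):\bar y=\bar x\},\qquad A=\mathcal O_{\mathcal X,\bar x}\otimes_{\K^\circ}\K .$$
The elements of $A$ are functions on $D_0$. For a set $D_\lambda$ with $x\in D_\lambda\subset D_0$, put
$$v_\lambda(f)=\inf_{y\in D_\lambda}\val f(y),\qquad\tilde A_\lambda=\{f\in A:v_\lambda(f)\ge0\}/\{f:v_\lambda(f)>0\},\qquad Z_\lambda=\Spec\tilde A_\lambda .$$
We write $\tilde f$ for the class of $f$. Evaluation at $y\in D_\lambda$ defines a $\kk$-point $\tilde y$ of $Z_\lambda$.

\begin{defi}\label{path}
A \emph{canonical path} at $x$ is a decreasing family $(D_\lambda)_{\lambda\ge0}$ of sets containing $x$, starting at $D_0$, such that $D_\lambda=\bigcap_{\mu<\lambda}D_\mu$ for $\lambda>0$, and such that the following hold for every $\lambda\ge0$.
\begin{itemize}
\item[(P1)] $v_\lambda$ is a valuation, $\tilde A_\lambda$ is essentially of finite type over $\kk$, and $\tilde x\in Z_\lambda$ is an $n$-dimensional klt point. Let $w_\lambda$ be its normalized minimizer.
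\item[(P2)] If $v_\lambda(f)=0$, then $v_{\lambda+\delta}(f)=\delta\,w_\lambda(\tilde f)$ for all sufficiently small $\delta>0$.
\item[(P3)] There are finitely many nonzero $f_j\in A$ such that, for all sufficiently small $\delta>0$,
$$D_{\lambda+\delta}=\{y\in D_\lambda:\ \tilde y=\tilde x,\ \val f_j(y)\ge v_{\lambda+\delta}(f_j)\text{ for all }j\}.$$
\end{itemize}
\end{defi}

\begin{lem}\label{unique}
There is at most one canonical path at $x$.
\end{lem}

\begin{proof}
Suppose that $D$ and $D'$ are different canonical paths. By the intersection property, there is a largest $\lambda$ such that they agree on $[0,\lambda]$. By (V1) they have the same $w_\lambda$. Let $f_j$ be the functions in (P3) for $D$. By (P2), $v'_{\lambda+\delta}(f_j)=v_{\lambda+\delta}(f_j)$ for small $\delta$. A point $y\in D'_{\lambda+\delta}$ satisfies $\tilde y=\tilde x$ and $\val f_j(y)\ge v'_{\lambda+\delta}(f_j)$, so it lies in $D_{\lambda+\delta}$. By symmetry $D_{\lambda+\delta}=D'_{\lambda+\delta}$ for all small $\delta$, a contradiction.
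\end{proof}

The existence of the path is part of Theorem \ref{balls} below.

\begin{defi}\label{gamma}
For the canonical path at $x$, let $\lambda_*(x)=\inf\{\lambda\ge0: Z_\lambda\text{ is smooth at }\tilde x\}$. Define
$$\gamma(M)=\sup_{x\in X(\K)}\lambda_*(x).$$
\end{defi}

\subsection{Sequences as $\K$-points}
Let $t_i\to\infty$, put $\ep_i=e^{-t_i/2}$, and let $\mathcal U$ be a nonprincipal ultrafilter on $\mathbb N$. All limits in $i$ are taken along $\mathcal U$. For a sequence $a=(a_i)$ of complex numbers, put
$$\val a=\lim\frac{\log|a_i|}{\log\ep_i}\in[-\infty,\infty].$$
The sequences with $\val>-\infty$, modulo those with $\val=\infty$, form Robinson's field \cite{LR}. It is algebraically closed and spherically complete. It contains $\C$ and the elements $\ep^a=(\ep_i^a)$, $a\in\R$.

The classes of $(t_i^a)$, with $a$ in a $\mathbb Q$-basis of $\R$, are algebraically independent over $\C$ in the residue field. So the residue field is isomorphic to $\kk$ over $\C$. By Kaplansky's theorem \cite{Kap}, Robinson's field is isomorphic to $\K$ as a valued field, by an isomorphism fixing $\C$ and all $\ep^a$. We identify the two fields. Note that $\mathcal X$ is defined by means of $\C$ and the $\ep^a$ only.

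A sequence $y_i\in M$ now defines a point $y\in X(\K)$. Since $M$ is smooth, every point arises in this way, by Hensel's lemma. By (E4), the number $\val d_{t_i}(x_i,y_i)$ depends only on $x$ and $y$.

Similarly, a sequence $s$ of sections of $L^k$ whose coefficients have $\val>-\infty$ defines an element of $H^0(X,L^k)$. Suppose that $\nu(s)=0$. By (\ref{model}), $\val|s|_h(y)\ge0$, with equality exactly when the reduction of $s$ does not vanish at $\bar y$. As $W$ is reduced, we obtain for all $s$
\begin{equation}\label{sup}
\val\sup_M|s|_h=\nu(s).
\end{equation}

\begin{theo}\label{balls}
Let $x_i\in M$ be any sequence and $x\in X(\K)$ its class. Then $D_0$ and the sets
\begin{equation}\label{Dl}
D_\lambda=\{y\in X(\K):\val d_{t_i}(x_i,y_i)\ge\lambda\},\qquad\lambda>0,
\end{equation}
form a canonical path at $x$, and
$$\val r_{\Rm}(x_i,t_i)=\lambda_*(x).$$
The function $\lambda\mapsto\hvol(\tilde x,Z_\lambda)$ is a nondecreasing step function with finitely many jumps. If $\lambda>0$ is not a jump, then $Z_\lambda$ is a K-semistable Fano cone.
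\end{theo}

\section{Polynomials at small scales}

In this section we show that sections of bounded degree see the geometry of the flow at all scales (Proposition \ref{poly}).

We fix $t_i$, $\mathcal U$ and $x_i$, and drop the index $i$. Thus a point, a radius or a function means a sequence of them, and a statement holds if it holds for all $i$ in a set of $\mathcal U$. Constants do not depend on $i$. A \emph{scale} is a sequence $r$ in $(0,r_0]$. We write $r\ll r'$ if $r/r'\to0$, and $r\approx r'$ if the ratio has a finite positive limit. Let $B(r)=B_{t_i}(x_i,r_i)$, and let $(Y_r,o)$ be the limit in Theorem \ref{CW}. Put
$$\|f\|_r^2=r^{-2n}\int_{B(r)}|f|^2,\qquad N_f(r)=\log_2\frac{\|f\|_r}{\|f\|_{r/2}} .$$
A \emph{polynomial} is a function $s/s_0^k$ with $s\in H^0(M,L^k)$ and $k$ independent of $i$.

We often use the following principle, in which $\rho'=0$ is allowed.
\begin{itemize}
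\item[(O)] Let $\rho'\ll\rho$. If a statement about a radius holds at every scale $r$ with $\rho'\ll r\ll\rho$, then for some constant $\Lambda$ it holds at all radii in $[\Lambda\rho',\rho/\Lambda]$.
\end{itemize}
Otherwise one could choose counterexamples $r_i$ with $\min(r_i/\rho_i',\rho_i/r_i)\to\infty$. In the same way, by choosing the worst radius for each $i$, a bound or a limit which holds at every scale between two given scales holds uniformly there.

\subsection{Two applications of H\"ormander's estimate}
The first one follows \cite{DS1}.

\begin{lem}\label{peak}
\begin{itemize}
\item[(a)] If $k\,d(x,y)^2\ge C$, there is $\tau\in H^0(M,L^k)$ with $|\tau|\le C$, $\tau(x)=0$ and $|\tau(y)|\ge1/2$.
\item[(b)] For $R>1$ there is $c(R)>0$ with the following property. If $r=d(x,y)\ll1$, there is a holomorphic function $f$ on $B(Rr)$ with $|f|\le1$, $f(x)=0$ and $|f(y)|\ge c(R)$.
\item[(c)] If $r\ll1$, every holomorphic function $F$ on $Y_r$ is, on $B(o,R)$, a limit of holomorphic functions on $B(Rr)$.
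\end{itemize}
\end{lem}

\begin{proof}
Cut off the section in (E3) at distance about $\Lambda k^{-1/2}$ from $y$, and correct it by (E2). By (E1), the correction is $O(1/\Lambda)$ near $y$ and far from $y$. For large $\Lambda$ we obtain a section $\sigma_y$ with
$$|\sigma_y(y)|=1,\qquad|\sigma_y|+k^{-1/2}|\nabla\sigma_y|\le C,\qquad|\sigma_y|\le\tfrac14\ \text{ outside }B(y,Ck^{-1/2}).$$
A combination of $\sigma_y$ and $\sigma_x$ gives (a).

Now choose $k\approx r^{-2}$ with $kr^2$ so small that $\sigma=\sigma_x$ satisfies $|\sigma|\ge1/2$ on $B(2Rr)$. For (b), take $\tau$ of degree $jk$ with $j=j(R)$, and use a multiple of $\tau/\sigma^j$.

For (c), choose $R'>2R$ with $|\sigma|\le1/4$ outside $B(R'r)$. Let $\chi$ be a compactly supported cutoff function on $Y_r$ which equals $1$ on $B(o,R'+1)$. Let $\beta$ be a cutoff function which vanishes near the singular set. By the codimension bound, $1-\beta$ and $\nabla\beta$ can be made arbitrarily small in $L^2({\rm supp}\,\chi)$. Transplant $\chi\beta F$ to $M$ by the smooth convergence, and solve $\bar\partial g=\sigma^j\bar\partial(\chi\beta F)$. Then
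$$\lim\|g/\sigma^j\|_{2Rr}\le C2^{-j}+C_j\|\nabla\beta\|_{L^2}.$$
The function $\chi\beta F-g/\sigma^j$ is holomorphic on $B(2Rr)$. Choose $j$ large, then $\beta$, and use a diagonal argument.
\end{proof}

The second one is an approximation theorem of Bernstein-Walsh type. The point is that the degree does not depend on the scale.

\begin{lem}\label{runge}
Let $r'<r$ be scales with $r'\approx r$. Let $F=(f_1,\dots,f_N)$ consist of polynomials, with $|F|\le1$ on $B(r')$ and $|F|\ge3$ on $\partial B(r)$. Then for every holomorphic $g$ on $B(r)$ with $|g|\le1$, and every $\delta>0$, there is a polynomial $p$ with $\|g-p\|_{r'}\le\delta$.
\end{lem}

\begin{proof}
Write $f_a=s_a/s_0^q$. Give $L^{qj+1}$ the singular metric $(|s_0^q|^2+\sum|s_a|^2)^{-j}h$. On $B(r)$ its curvature is at least $\omega+\sqrt{-1}\partial\bar\partial\log(1+|F|^2)$. Let $\chi$ be a function of $|F|^2$ which equals $1$ for $|F|^2\le4$ and $0$ for $|F|^2\ge8$. Then $\chi g$ extends by zero outside $B(r)$. The length of $\bar\partial\chi$ with respect to the curvature form is bounded by an absolute constant. So we can solve $\bar\partial(\eta s_0^{qj+1})=g\,\bar\partial\chi\,s_0^{qj+1}$ with
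$$\int_M|\eta|^2(1+|F|^2)^{-j}|s_0|_h^2\le C\,5^{-j}r^{2n}.$$
The function $p=\chi g-\eta$ is a polynomial, and $\|g-p\|_{r'}^2\le C(2/5)^j$.
\end{proof}

\subsection{Necks}

\begin{lem}\label{steps}
Let $\rho'\ll\rho$, let $\mathcal D\subset\R$ be finite, and let $\Phi_i$ be continuous functions of the radius. Suppose that for every scale $r$ with $\rho'\ll r\ll\rho$, the functions $R\mapsto\Phi_i(Rr_i)$ converge locally uniformly to a nondecreasing function $R\mapsto\Phi(Rr)$, whose limits at $0$ and $\infty$ lie in $\mathcal D$.

Then $\Phi$ is nondecreasing on these scales. Moreover, there are scales $\rho\gg\sigma_1\gg\dots\gg\sigma_j\gg\rho'$ with $\Phi(\sigma_a)\notin\mathcal D$, such that $\Phi$ is a constant in $\mathcal D$ between any two consecutive members of this chain. Here ``between'' refers to the relation $\ll$.
\end{lem}

\begin{proof}
Suppose that $r'<r$ and $\Phi(r')>c>\Phi(r)$ with $c\notin\mathcal D$. Let $r''_i$ be the smallest radius above $r_i'$ at which $\Phi_i=c$. The monotonicity in $R$ gives $r'\ll r''$. Hence $\Phi(Rr'')\ge c$, and so $\Phi(Rr'')=c$, for all $R<1$. This contradicts $c\notin\mathcal D$.

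Choose one number $c$ in each gap of $\mathcal D$. If $c$ is a value of $\Phi$, choose a scale $\sigma$ with $\Phi(\sigma)=c$. The function $\Phi(R\sigma)$ takes values on both sides of $c$. So by monotonicity $\Phi\ne c$ at all scales not comparable to $\sigma$. Order these scales and discard repetitions up to $\approx$. Between two consecutive ones, $\Phi$ avoids all the chosen numbers. There the limits of $\Phi(Rr)$ at $0$ and $\infty$ are one and the same element of $\mathcal D$, independent of $r$.
\end{proof}

Let $V(r)$ be the volume ratio of $B(r)$, and let $r\ll1$. By a diagonal argument, each of the limits of $V(Rr)$ at $R=0$ and $R=\infty$ is the constant volume ratio of some $Y_{r'}$. So it is the density of a cone, and lies in a fixed finite set. Lemma \ref{steps}, applied to $-V$, gives scales
$$r_0=\rho_0\gg\rho_1\gg\dots\gg\rho_\ell,\qquad\rho_{\ell+1}=0,$$
and numbers $\Theta_0<\dots<\Theta_\ell=1$. If $\rho_{l+1}\ll r\ll\rho_l$, then $Y_r$ is a cone of density $\Theta_l$. We call this set of scales the $l$-th \emph{neck}. For K\"ahler-Einstein metrics such a decomposition is due to Sun \cite{Sun}.

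The base point of $Y_{\rho_\ell}$ has density $1$, so the convergence is smooth near it. If $\ell\ge1$, then $V(\rho_\ell)\neq1$, so $Y_{\rho_\ell}$ is not a flat manifold with Euclidean volume growth. Therefore
\begin{equation}\label{rRm}
r_{\Rm}(x_i,t_i)\approx\rho_\ell .
\end{equation}

In what follows $d$ denotes a positive transcendental number. Thus $R_d(Y_r)=0$ for every cone $Y_r$.

\begin{lem}\label{neck}
Consider the $l$-th neck.
\begin{itemize}
\item[(a)] For each $d$ there is $\Lambda$ such that for $r\in[\Lambda\rho_{l+1},\rho_l/\Lambda]$ and holomorphic $f$ on $B(r)$,
$$N_f(r)\le d\ \Longrightarrow\ N_f(r/2)\le d.$$
\item[(b)] The numbers $\dim R_a(Y_r)$ are the same at all scales of the neck. Put $S=\{a:R_a(Y_r)\neq0\}$ and $n_d=\sum_{a<d}\dim R_a(Y_r)$. For large $\Lambda$ and $r$ as in (a), there is an $n_d$-dimensional space of holomorphic functions on $B(r)$ on which $N_f(r)\le d$.
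\item[(c)] There are $d_0,c>0$ with the following property. For every scale $r$ of the neck and every $y\in Y_r$ with $d(o,y)=1$, there is $F\in R_a(Y_r)$ with $0<a<d_0$, $\|F\|_1=1$ and $|F(y)|\ge c$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By (O) it suffices to consider a scale of the neck. If the implication fails, $f/\|f\|_{r/2}$ converges to a function $F$ with $\|F\|_1\le2^d$, $\|F\|_{1/2}=1$ and $\|F\|_{1/4}\le2^{-d}$. On the cone, $\|F\|_R^2=\sum c_aR^{2a}$ with $c_a\ge0$. Equality in the Cauchy-Schwarz inequality forces $F\in R_d(Y_r)=0$, which is absurd.

(b) Let $n(r)$ be the largest dimension of a space of holomorphic functions on $B(r)$ on which $N_f(r)\le d$. At a scale of the neck, $n(r)\ge\sum_{a<d}\dim R_a(Y_r)$ by Lemma \ref{peak}(c). Conversely, a basis of such a space which is orthonormal for $\|\cdot\|_{r/2}$ converges to an orthonormal family. The span of the limit contains no nonzero function whose expansion starts above degree $d$. So equality holds. In particular $n(r)=n(r/2)$ at every scale of the neck. By (O), $n$ is constant along dyadic sequences in $[\Lambda\rho_{l+1},\rho_l/\Lambda]$. Since $d$ is arbitrary, (b) follows.

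(c) Lemma \ref{peak}(b) gives a holomorphic function $G$ on $B(o,4)$ with $|G|\le1$, $G(o)=0$ and $|G(y)|\ge c(4)$. The part of $G$ of degree at least $d_0$ has norm $\|\cdot\|_2\le C2^{-d_0}$. Estimate (E1) holds on $Y_r$ by Lemma \ref{peak}(c), so this part is less than $c(4)/2$ at $y$ if $d_0$ is large. One of the remaining homogeneous terms, whose number is bounded by (b), gives $F$.
\end{proof}

\subsection{Passing from one neck to the next}

\begin{prop}\label{poly}
\begin{itemize}
\item[(a)] For every $l$ and $d$ there are an $n_d$-dimensional space $P$ of polynomials, a scale $r_P\approx\rho_l$ and a constant $\Lambda$, such that $N_p(2^{-j}r_P)\le d$ for all $0\ne p\in P$ and all $j\ge0$ with $2^{-j}r_P\ge\Lambda\rho_{l+1}$.
\item[(b)] If $0<r=d(x,y)\le r_0/2$, there are $c>0$ and a polynomial $f\ne0$ with $f(x)=0$ and $|f(y)|\ge c\|f\|_{2r}$.
\item[(c)] For every polynomial $f\ne0$, the function $N_f$ is bounded on $(0,r_0]$.
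\end{itemize}
\end{prop}

\begin{proof}
We prove (a) and (b) together, by induction on $l$. For $r\approx\rho_0$, (b) follows from Lemma \ref{peak}(a).

\textbf{Step 1:} \emph{(b) for $r\approx\rho_l$ implies (a) for the $l$-th neck.} Choose $d'<d$ with $n_{d'}=n_d$, and put $r=\rho_l/\Lambda$ with $\Lambda$ large. Lemma \ref{neck} gives an $n_d$-dimensional space $H$ of holomorphic functions on $B(r)$ with $N_g(2^{-j}r)\le d'$ for $0\neq g\in H$ and every fixed $j$.

Apply (b) at the points of $\partial B(r/2)$. By (E1) and compactness in the limit, finitely many of the resulting polynomials form a map $F$ with $F(x)=0$, $\|F\|_r\le C$ and $|F|\ge3$ on $\partial B(r/2)$. By (E1), $|F|\le1$ on $B(r_P)$, where $r_P=2^{-j}r$ for some fixed $j$. By Lemma \ref{runge}, an orthonormal basis of $H$ can be approximated by polynomials as well as we like in $\|\cdot\|_{r_P}$. The norms $\|\cdot\|_r$ and $\|\cdot\|_{r_P/2}$ are comparable on $H$. So the approximations span a space $P$ of dimension $n_d$ with $N_p(r_P)\le d$. Now (a) follows from Lemma \ref{neck}(a).

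At a scale $r$ of the neck, an orthonormal basis of $P$ converges to $n_d$ orthonormal functions on $Y_r$ of growth at most $d$. Hence
\begin{equation}\label{Pconv}
(P,\|\cdot\|_r)\longrightarrow\bigoplus_{a<d}R_a(Y_r).
\end{equation}

\textbf{Step 2:} \emph{(a) for the $l$-th neck implies (b) in this neck and for $r\approx\rho_{l+1}$.} Take $d>d_0$. By (\ref{Pconv}), Lemma \ref{neck}(c) and (O), there are $c$ and $\Lambda$ such that
\begin{equation}\label{sep}
\max_{p\in P,\ \|p\|_r=1}|p(y)-p(x)|\ge c\qquad\text{whenever }r=d(x,y)\in[\Lambda\rho_{l+1},\rho_l/\Lambda].
\end{equation}
This gives (b) in the neck.

For $r$ in this range, let $p_a$ be an orthonormal basis of $(P,\|\cdot\|_r)$, and put $F=\frac3c(p_a-p_a(x))_a$. Then $|F|\ge3$ on $\partial B(r)$. By (E1), $|F|\le1$ on $B(c'r)$, with $c'$ independent of $r$. Given $y$ with $d(x,y)\approx\rho_{l+1}$, choose such an $r\approx\rho_{l+1}$ with $c'r\ge2d(x,y)$. Lemma \ref{peak}(b) gives a bounded holomorphic function on $B(r)$ which separates $x$ from $y$. Approximate it on $B(c'r)$ by Lemma \ref{runge}, and subtract the value at $x$. This proves (b) for $y$, and completes the induction.

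\textbf{Step 3:} \emph{Proof of (c).} Let $f=s/s_0^k$. The section $s/\sup|s|$ converges to a nonzero section on the irreducible compact space $Y_{\rho_0}$. Hence
\begin{equation}\label{top}
\sup_M|s|_h\approx\|f\|_{r_0},
\end{equation}
and a multiple of $f$ converges near $o$ to a nonzero holomorphic function.

Suppose inductively that $N_f$ is bounded on $[\Lambda\rho_l,r_0]$, and that a multiple of $f$ converges near $o\in Y_{\rho_l}$ to $f_\infty\not\equiv0$. By irreducibility, $N_f$ is bounded at the scales $r\approx\rho_l$. Let $G$ be the limit of an orthonormal basis of $(P,\|\cdot\|_{r_P})$, with $P$ as in Step 2. By (a) and (\ref{sep}),
$$|G(y)-G(o)|\ge c\,d(o,y)^d\qquad\text{for $y$ near }o.$$
Take a holomorphic disc $\phi(\zeta)$ with $\phi(0)=o$ and $f_\infty\circ\phi\not\equiv0$. Then $d(o,\phi(\zeta))^d\le C|\zeta|$, while $f_\infty\circ\phi$ vanishes to finite order. With (E1), this gives $\|f_\infty\|_\delta\ge\delta^{D}$ for some $D$ and all small $\delta$.

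Fix a transcendental $d_1>D$. Then $N_{f_\infty}(\delta)<d_1$ for some arbitrarily small $\delta$. By Lemma \ref{neck}(a), $N_f$ is bounded on $[\Lambda'\rho_{l+1},r_0]$ for some $\Lambda'$. If $l<\ell$, then $f/\|f\|_{\Lambda'\rho_{l+1}}$ converges to a nonzero holomorphic function on the irreducible space $Y_{\rho_{l+1}}$, and the induction continues.
\end{proof}

\section{Reductions of metric balls}

In this section we prove Theorem \ref{balls}. Let $D_\lambda$ be defined by (\ref{Dl}), and put $\lambda_l=\val\rho_l$. By (\ref{rRm}) and (E4),
$$0=\lambda_0\le\lambda_1\le\dots\le\lambda_\ell<\lambda_{\ell+1}=\infty.$$
Every scale $r$ with $\lambda_l<\val r<\lambda_{l+1}$ belongs to the $l$-th neck.

\subsection{The valuations $v_\lambda$}
We first note that
\begin{equation}\label{D0}
D_0=\{y:\val d(x,y)>0\}.
\end{equation}
Indeed, if $\val d(x,y)>0$, then $\bar y=\bar x$ by the gradient estimate for sections. If $\val d(x,y)=0$, then Lemma \ref{peak}(a), or Proposition \ref{poly} with (\ref{top}), gives a section $s$ with $s(x)=0$ and $\val|s|_h(y)=\val\sup|s|_h$. So $\bar y\ne\bar x$.

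By (\ref{sup}) and (\ref{top}), $\val\|s/s_0^k\|_{r_0}=\nu(s)$. The polynomials for which this number is greater than $-\infty$, modulo those for which it is $\infty$, form the coordinate ring $A'$ of $X\setminus\{s_0=0\}$. By Proposition \ref{poly}(c), $\val\|f\|_r$ is a Lipschitz function of $\val r$. By (E1) and (\ref{D0}), it follows that
\begin{equation}\label{vl}
v_\lambda(f)=\val\|f\|_r\qquad\text{for $f\in A'$ and every scale $r$ with }\val r=\lambda.
\end{equation}
The gradient estimate also gives
\begin{equation}\label{lip}
v_{\lambda+\delta}(f-f(x))\ge v_\lambda(f)+\delta .
\end{equation}

The ring $A$ is the localization of $A'$ at the elements $g$ with $v_0(g)=\val g(x)=0$. By (\ref{lip}), these reduce to nonzero constants in $\tilde A_\lambda$ for $\lambda>0$. So we may work with $A'$ in place of $A$. This does not change $Z_\lambda$ for $\lambda>0$, and it replaces $Z_0$ by an affine neighborhood of $\bar x$ in $W_\kk$.

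\begin{lem}\label{slopes}
Each $v_\lambda$ is a valuation. For $0\ne f\in A'$, the function $v(f):\lambda\mapsto v_\lambda(f)$ is continuous and piecewise affine, with finitely many pieces. On $[\lambda_l,\lambda_{l+1}]$ it is concave, with slopes in the set $S$ of the $l$-th neck.

If $v(f)$ is affine with slope $a$ near $\mu\in(\lambda_l,\lambda_{l+1})$, and $\val r=\mu$, then $f/\|f\|_r$ converges to an element of $R_a(Y_r)$.
\end{lem}

\begin{proof}
For $r\ll1$, the function $f/\|f\|_r$ converges to a nonzero function $F$ on $Y_r$, whose growth is bounded independently of $r$. As $Y_r$ is irreducible, $\|fg\|_r\approx\|f\|_r\|g\|_r$. So $v_\lambda$ is a valuation.

In a neck, $N_F(R)$ is nondecreasing, and its limits at $0$ and $\infty$ lie in a fixed finite subset of $S$. So Lemma \ref{steps} applies to $N_f$. Summing $N_f$ over dyadic radii, and using (O), we get the description of $v(f)$.

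For the last assertion, let $R>0$. If $N_f(Rr)\le d$ with $d<a$, then by Lemma \ref{neck}(a) the slope to the right of $\mu$ is at most $d$. If $N_f(Rr)>d$ with $d>a$, then by the same lemma the slope to the left of $\mu$ is at least $d$. Both are impossible. Thus $N_F\equiv a$, and $F$ is homogeneous of degree $a$.
\end{proof}

Fix a compact interval $I=[\alpha,\beta]\subset[\lambda_l,\lambda_{l+1}]$ with $\alpha<\beta$.

\begin{lem}\label{pure}
For each $a\in S$ there is a space $P^a$ of polynomials with the following properties.
\begin{itemize}
\item[(a)] For $0\neq p\in P^a$, the function $v(p)$ is affine on $I$ with slope $a$.
\item[(b)] If $\alpha<\val r<\beta$, then $(P^a,\|\cdot\|_r)$ converges to $R_a(Y_r)$.
\item[(c)] If $v(f)$ is affine with slope $a$ on an interval $J\subset I$, there is $p\in P^a$ with $v(f-p)>v(f)$ in the interior of $J$.
\end{itemize}
\end{lem}

\begin{proof}
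Take $d>a$ and $P$ as in Proposition \ref{poly}. Choose scales $r',r''$ in the neck with $\val r'=\alpha$ and $\val r''=\beta$. Choose a basis $f_j$ of $P$ which is orthonormal for $\|\cdot\|_{r'}$ and orthogonal for $\|\cdot\|_{r''}$. Let $G(r)$ be its Gram determinant for $\|\cdot\|_r$. By (\ref{Pconv}),
$$G(r/2)/G(r)\longrightarrow\prod_{b<d}4^{-b\dim R_b}$$
uniformly for $r''\le r\le r'$. Hence $g(\mu)=\frac12\val G(r)$, where $\mu=\val r$, is an affine function on $I$.

Hadamard's inequality gives $\sum_jv_\mu(f_j)\le g(\mu)$, with equality at $\alpha$ and $\beta$. Each $v(f_j)$ is concave. So equality holds on $I$, and each $v(f_j)$ is affine. The equality also shows that all eigenvalues of the Gram matrix of the $f_j/\|f_j\|_r$ have valuation $0$. That is,
\begin{equation}\label{orth}
v_\mu\Big(\sum c_jf_j\Big)=\min_j\big(\val c_j+v_\mu(f_j)\big),\qquad\mu\in I.
\end{equation}

Let $P^b$ be the span of those $f_j$ which have slope $b$. Then (a) follows from (\ref{orth}). By Lemma \ref{slopes}, $P^b$ converges to a subspace of $R_b(Y_r)$ of the same dimension, and $b<d$. The dimensions add up to $n_d$, which proves (b).

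For (c), take $\mu$ in the interior of $J$, and $r=\ep^\mu$. Let $p$ be the orthogonal projection of $f$ to $P^a$ for $\|\cdot\|_r$. Then $v(p)\ge v(f)$ on $J$. So, unless $f=p$, the function $v(f-p)-v(f)$ is concave and nonnegative on $J$. If it vanishes at an interior point, it vanishes on $J$. In that case Lemma \ref{slopes} shows that $(f-p)/\|f-p\|_r$ converges to a unit vector of $R_a(Y_r)$. By (b) this vector is orthogonal to $R_a(Y_r)$, a contradiction.
\end{proof}

\subsection{The rings $\tilde A_\lambda$}
Let $v_\lambda(f)=0$. The function $v(f)$ near $\lambda$ depends only on $\tilde f$. Let $w_\lambda(\tilde f)$ be its right slope at $\lambda$. For $\lambda>0$, let $\deg\tilde f$ be its left slope. Then $\deg$ defines an increasing filtration of $\tilde A_\lambda$, and $w_\lambda$ is a valuation. It is centered at $\tilde x$, by (\ref{lip}) and the inequality $\val f(x)\ge v_{\lambda+\delta}(f)$. We have to prove that $w_\lambda$ is the normalized minimizer.

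\begin{lem}\label{graded}
For $\mu\in(\alpha,\beta)$, the ring $\tilde A_\mu$ is graded, and its part of degree $a$ is the reduction of $P^a$. There are graded isomorphisms
$$\gr_{\deg}\tilde A_\lambda\cong\tilde A_\mu\quad(\alpha<\lambda\le\beta),\qquad\gr_{w_\lambda}\tilde A_\lambda\cong\tilde A_\mu\quad(\alpha\le\lambda<\beta).$$
\end{lem}

\begin{proof}
Apply Lemma \ref{pure}(c) on a short interval to the left of $\lambda$. It shows that an element of degree $a$ agrees with the reduction of an element of $P^a$, up to elements of lower degree. On a short interval to the right of $\lambda$, it gives the same statement for $w_\lambda$, up to elements of higher valuation. So both associated graded rings are the direct sum of the reductions of the $P^a$. As $S$ is discrete, so is $\tilde A_\mu$.

If $p\in P^a$ and $q\in P^b$, Lemma \ref{pure}(c) gives $p*q\in P^{a+b}$ with $v(pq-p*q)>v(pq)$ on $(\alpha,\beta)$. Hence the product is induced by $*$ in each of these rings. The isomorphisms are given by multiplying $P^a$ by $\ep^{a(\lambda-\mu)}$.
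\end{proof}

To control the canonical class we use $\theta$. For polynomials $f_1,\dots,f_{nm}$, the function
$$\vartheta(f_1,\dots,f_{nm})=\big\langle\theta,(df_1\wedge\dots\wedge df_n)\otimes\dots\otimes(df_{nm-n+1}\wedge\dots\wedge df_{nm})\big\rangle$$
is again a polynomial. By (E1),
\begin{equation}\label{theta}
v_\lambda(\vartheta(f_1,\dots,f_{nm}))\ge\sum_j v_\lambda(f_j)-nm\lambda .
\end{equation}
So $\ep^{nm\lambda}\vartheta$ induces an operator $\vartheta_\lambda$ on $\tilde A_\lambda$, which is a derivation in each variable. It defines a regular section of $K^{-m}$ on the smooth locus of $Z_\lambda$.

If $f_j\in P^{a_j}$, the right side of (\ref{theta}) is affine on $I$ and the left side is concave. So equality at one interior point implies equality on $I$. It follows that $\vartheta_\mu$ is homogeneous of degree $-nm$ for $\mu\in(\alpha,\beta)$. It also follows that $\vartheta_\beta$ lowers $\deg$ by at least $nm$, and induces $\vartheta_\mu$ on $\gr_{\deg}\tilde A_\beta$.

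\begin{lem}\label{klt}
Let $\mathcal Y\to T$ be a flat affine family of finite type and relative dimension $n$ over a normal variety, with a klt fibre $\mathcal Y_0$. Let $\vartheta$ be a regular section of $K_{\mathcal Y/T}^{-m}$ on the relative smooth locus, with no zeros on the smooth locus of $\mathcal Y_0$. Then, in a neighborhood of $\mathcal Y_0$, the section $\vartheta$ trivializes $-mK_{\mathcal Y/T}$ and the fibres are klt.
\end{lem}

\begin{proof}
Near $\mathcal Y_0$ the fibres and the total space are normal. Let $E$ be the closure of a component of the zero divisor of $\vartheta$. If $E$ meets $\mathcal Y_0$, the intersection has dimension at least $n-1$. It then meets the smooth locus of the normal variety $\mathcal Y_0$, which is excluded. So $\vartheta$ is a trivialization near $\mathcal Y_0$. Finally, being klt is an open condition in $\mathbb Q$-Gorenstein families.
\end{proof}

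\begin{prop}\label{semistable}
For $\mu\in(\alpha,\beta)$, $Z_\mu$ is a K-semistable Fano cone. Its grading has log discrepancy $n$, and $\hvol(\tilde x,Z_\mu)=n^n\Theta_l$. The scheme $Z_\beta$ is an $n$-dimensional klt variety.
\end{prop}

\begin{proof}
Put $r=\ep^\mu$. We show that $Z_\mu$ specializes to the metric cone $Y_r$. Let $\mathcal O\subset\kk$ be the image of the bounded sequences. It is a valuation ring, and taking limits identifies its residue field with $\C$. Let $\mathcal R\subset\tilde A_\mu$ be the image of the polynomials with $\|f\|_r$ bounded. It is an $\mathcal O$-algebra preserved by $\vartheta_\mu$, and taking limits defines a homomorphism $\mathcal R\to R(Y_r)$.

Choose an orthonormal basis of each $(P^a,\|\cdot\|_r)$. By Lemma \ref{graded}, together they reduce to a basis of $\tilde A_\mu$. By Lemma \ref{pure}(b), they converge to an orthonormal basis of $R(Y_r)$. So a finite combination of them has bounded norm if and only if its coefficients are bounded. Thus $\mathcal R$ is graded, its graded pieces are free of finite rank, and
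$$\mathcal R\otimes_{\mathcal O}\kk=\tilde A_\mu,\qquad\mathcal R\otimes_{\mathcal O}\C=R(Y_r).$$

By Nakayama's lemma in each degree, lifts of homogeneous generators of $R(Y_r)$ generate $\mathcal R$. So $\mathcal R$ defines an $\mathcal O$-point of a multigraded Hilbert scheme, which is of finite type over $\C$ \cite{HS}. The operator $\vartheta_\mu$ is determined by its values on the generators. Hence $\mathcal R$ and $\vartheta_\mu$ are defined over a finitely generated $\C$-subalgebra of $\mathcal O$. We may take it to be normal, since $\mathcal O$ is integrally closed. We obtain a flat family $\mathcal Y\to T$ of graded affine schemes over a normal complex variety. Its fibre over a closed point $0$ is $Y_r$, and its generic fibre becomes $Z_\mu$ over $\kk$.

On $Y_r$, the section $\vartheta_\mu$ is the limit of the rescaled $\theta$, so it has no zeros. Apply Lemma \ref{klt}. The grading contracts each fibre to its vertex, so after shrinking $T$ we have a $\mathbb Q$-Gorenstein family of Fano cones.

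On each fibre the grading has log discrepancy $n$, because $\vartheta_\mu$ has degree $-nm$. Its volume depends only on the Hilbert function. So its normalized volume is $\hvol(o,Y_r)=n^n\Theta_l$. By (V3), a very general fibre has $\hvol\ge n^n\Theta_l$, so there the grading is a minimizer. Now $\kk$ is isomorphic to $\C$ over any countable algebraically closed subfield of $\C$. Such an isomorphism, over a large enough subfield, carries $Z_\mu$ to a very general fibre. This proves the assertions about $Z_\mu$.

Since $\gr_{\deg}\tilde A_\beta\cong\tilde A_\mu$ is finitely generated, so is $\tilde A_\beta$. Choose generators which lift homogeneous ones. Perturb their degrees to rational numbers, preserving all rational linear relations among the degrees. A small perturbation changes neither the initial ideal nor the leading terms of the finitely many values of $\vartheta_\beta$ on the generators. The Rees algebra then gives a flat family over $\mathbb A^1$ with general fibre $Z_\beta$ and special fibre $Z_\mu$, in which $\vartheta_\beta$ specializes to $\vartheta_\mu$. Its $\mathbb G_m$-action contracts the total space to the vertex of $Z_\mu$. By Lemma \ref{klt}, $Z_\beta$ is klt of dimension $n$.
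\end{proof}

\subsection{Completion of the proof of Theorem \ref{balls}}
The intersection property in Definition \ref{path} is clear from (\ref{Dl}). Every $\lambda>0$ is the right endpoint of an interval $I$ as above, so $Z_\lambda$ is klt by Proposition \ref{semistable}. The variety $Z_0$ is klt because $W$ is. This proves (P1).

Let $\lambda\ge0$, and choose $l$ with $\lambda_l\le\lambda<\lambda_{l+1}$. Take $I=[\lambda,\beta]\subset[\lambda_l,\lambda_{l+1}]$. By Lemma \ref{graded} and Proposition \ref{semistable}, the graded ring of the right slope $w_\lambda$ defines an $n$-dimensional K-semistable Fano cone. In particular, the rational rank of $w_\lambda$ and the transcendence degree of its residue field add up to $n$, so $w_\lambda$ is quasi-monomial. By (V4), $w_\lambda$ is the normalized minimizer at $\tilde x$. This proves (P2), and also
\begin{equation}\label{volume}
\hvol(\tilde x,Z_\lambda)=n^n\Theta_l\qquad\text{for }\lambda_l\le\lambda<\lambda_{l+1}.
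\end{equation}

For (P3), let $f_j$ run over the bases (\ref{orth}) of the spaces $P^a$ with $0<a<d_0$, and let $\mu\in(\lambda,\beta)$. A point $y\in D_\mu$ satisfies $\val f_j(y)\ge v_\mu(f_j)$. By (\ref{lip}), it also satisfies $\tilde y=\tilde x$ in $Z_\lambda$.

Conversely, let $y\in D_\lambda\setminus D_\mu$. Put $r=d(x,y)$ and $\mu'=\val r\in[\lambda,\mu)$. If $\mu'=\lambda$, then Proposition \ref{poly}(b) gives $f$ with $f(x)=0$ and $\val f(y)=v_\lambda(f)=0$. So $\tilde y\ne\tilde x$. If $\mu'>\lambda$, then Lemmas \ref{neck}(c) and \ref{pure}(b) give $p\in P^a$ with $0<a<d_0$ and $|p(y)|\ge c\|p\|_r$. Thus
$$\val p(y)=v_{\mu'}(p)<v_\mu(p).$$
By (\ref{orth}), $\val f_j(y)<v_\mu(f_j)$ for some $j$. This proves (P3).

By (\ref{volume}) and (V2), $Z_\lambda$ is smooth at $\tilde x$ exactly when $\lambda\ge\lambda_\ell$. With (\ref{rRm}) we get $\lambda_*(x)=\lambda_\ell=\val r_{\Rm}(x_i,t_i)$. By (\ref{volume}), the jumps of $\hvol(\tilde x,Z_\lambda)$ are the positive $\lambda_l$. The last assertion of the theorem is then contained in Proposition \ref{semistable}. \qed

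\section{Proofs of Theorem \ref{main} and Theorem \ref{second}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t_i\to\infty$ and $\mathcal U$ be arbitrary. Every $x\in X(\K)$ is the class of a sequence $x_i$. By Theorem \ref{balls} and Lemma \ref{unique}, there is a unique canonical path at $x$, and
$$\lambda_*(x)=\val r_{\Rm}(x_i,t_i)\le\val\min_Mr_{\Rm}(\cdot,t_i).$$
Equality holds if $x_i$ minimizes $r_{\Rm}(\cdot,t_i)$. We have $(\min_Mr_{\Rm})^{-2}=\max(1,\max_M|\Rm|)$. Also $\max_M|\Rm|$ has a positive lower bound, since the average scalar curvature is a positive constant. Therefore
$$\gamma(M)=\lim_{\mathcal U}\frac1{t_i}\log\max_M|\Rm(\omega(t_i))|.$$
The left side does not involve $t_i$, $\mathcal U$ or $\omega_0$. So the limit exists as $t\to\infty$ and equals $\gamma(M)$. It is finite by (E4).

If $W$ is smooth, then $\lambda_*\equiv0$. If $W$ is singular, choose $x$ such that $\bar x$ is a singular point. Then $\hvol(\tilde x,Z_0)<n^n$, so (\ref{volume}) gives $\lambda_*(x)=\lambda_\ell>0$.

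Finally, an automorphism $\sigma$ of the field $\C$ extends to $\kk$, and coefficientwise to $\K$. By uniqueness it carries $v_M$ to $v_{M^\sigma}$, and it carries canonical paths to canonical paths. So $\gamma(M^\sigma)=\gamma(M)$. There are only countably many projective varieties up to automorphisms of $\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
A point of $M$ defines a point of $X(\K)$ which does not depend on $t_i$ or $\mathcal U$. By Theorem \ref{balls}, the limits in (1) therefore exist, and they equal $-\frac12\lambda_*(x)$ and $-\frac12\sup(\{0\}\cup\{\lambda:y\in D_\lambda\})$.

For any sequence $(x_i,t_i)$ with $t_i\to\infty$, the same theorem gives
$$\val r_{\Rm}(x_i,t_i)=\lambda_*(x)=\val r'_{\Rm}(x_i,t_i).$$
This proves (2).

For (3), suppose that $\lambda>0$ is not a jump of $\hvol(\tilde x,Z_\lambda)$. For any $t_i$ and $\mathcal U$, the scale $r=\ep^\lambda$ lies in a neck, and $r_i^{-2}=e^{\lambda t_i}$. So the limit $Y_r$ is a Ricci-flat K\"ahler cone.

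The group ${\rm Aut}(\kk/\C)$ acts on $\K$ and fixes $\mathcal X$ and $x$. By Lemma \ref{unique} it preserves the canonical path. So it acts semilinearly on $\tilde A_\lambda$, and it preserves the grading, which is defined by slopes. Embed $Z_\lambda$ and $Y_r$ by bases of all their graded pieces of positive degree up to a large bound. The orbit of $Z_\lambda$ in the multigraded Hilbert scheme, under changes of these bases, is locally closed and invariant under ${\rm Aut}(\kk/\C)$. Hence it is the orbit of a complex point. This point is a K-semistable Fano cone $Z$ over $\C$ which depends only on $(M,x,\lambda)$.

The family $\mathcal Y\to T$ in the proof of Proposition \ref{semistable} shows that $Y_r$ lies in the closure of the orbit of $Z$. The automorphism group of the Ricci-flat cone $Y_r$ is reductive. As in \cite[Section 3.3]{DS2}, the slice theorem then gives an equivariant test configuration of $Z$ with central fibre $Y_r$. Since $Y_r$ is K-polystable, it is the unique K-polystable degeneration of $Z$ \cite{LWX}.
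\end{proof}

\section{Examples and remarks}

Suppose that near $\bar x$ the model $\mathcal X$ is a hypersurface $\{G(\eta)=0\}$, in coordinates $\eta_j$ centered at $x$. Suppose also that the normalized minimizer at $\bar x$ is given by weights $a_j$, for which the equation of $W$ has initial form $G_0$ of degree $e$, and that $\{G_0=0\}$ is its K-semistable cone. The first stage of the canonical path is then
$$D_\lambda=\{\val\eta_j\ge a_j\lambda\text{ for all }j\},$$
and $Z_\lambda$ is defined by the reduction of $\ep^{-e\lambda}G(\ep^{a_j\lambda}\eta_j)$. This stage lasts up to the first $\lambda>0$ at which the reduction differs from $G_0$.

\begin{ex}
Let $\mathcal X$ be given near a node of $W$ by $y_1^2+\dots+y_{n+1}^2=\ep^b$, with $n\ge2$. The weights are $a_j=n/(n-1)$, and $G=\sum\eta_j^2+2\sum x_j\eta_j$. The first stage ends when a linear term appears, and then $\tilde x$ is smooth. So
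$$\lambda_*(x)=\frac{n-1}n\min_j\val x_j,\qquad\max_x\lambda_*(x)=\frac{(n-1)b}{2n}.$$
If all singular points of $W$ are of this form, $\gamma(M)$ is the largest of these numbers.
\end{ex}

\begin{ex}
Let $n=3$, and let $\mathcal X$ be given by $y_1^2+y_2^2+y_3^2+y_4^{k+1}=\ep^b$ with $k\ge4$. The weights are $(2,2,2,1)$, and the cone is $(\C^2/\pm1)\times\C$. Again the first new term is linear, and
$$\lambda_*(x)=\min\Big(\frac12\min_{j\le3}\val x_j,\ \frac k3\val x_4\Big).$$
The point $(\ep^{b/2},0,0,0)$ gives $b/4$. The maximum is the larger number $kb/(3k+3)$, attained at $(0,0,0,\ep^{b/(k+1)})$. Thus different moving points which tend to the same singularity see different rates, and the supremum in Definition \ref{gamma} is needed.
\end{ex}

Our method ignores factors $e^{o(t)}$. If $W$ is smooth and the flow is of type II, Theorem \ref{main} shows that the curvature grows subexponentially, but gives no finer rate. For the same reason, we do not identify the non-conical Ricci-flat bubbles which occur at the exceptional values of $\lambda$ in Theorem \ref{second}.

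\end{document}
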